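\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Hypothesis}{Hypothesis}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\e{\epsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\jap}[1]{\langle #1\rangle}

\title{Conservative noise in supercritical wave equations: global regularity and scattering}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study energy-supercritical semilinear wave equations on $\R^d$, $d\geq3$, in which the velocity is rotated by a spatially smooth Gaussian noise acting inside a ball. The perturbation is linear and stationary in time, and it conserves the energy along every path. For every defocusing odd supercritical power and every bounded set of smooth compactly supported data, we construct a noise of this kind for which the solution is global, remains smooth and scatters, with probability arbitrarily close to one. This covers equations that are known to blow up in the absence of noise. We first show that a finely correlated noise acts as a friction, uniformly in time. A parabolic rescaling then relates a large friction to the nonlinear heat flow, which obeys a maximum principle.
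\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The defocusing wave equation
\begin{equation}\label{NLW}
\partial_t^2u=\Delta u-|u|^{p-1}u,\qquad u:[0,\infty)\times\R^d\to\C,
\end{equation}
is a basic test of how much regularity a conservation law can provide. For $p\leq1+4/(d-2)$ there is a satisfactory large data theory, see \cite{Gri,ShSt} for the critical power. Above this threshold the energy gives no control of small scales. Smooth global solutions are then known for small data and for special families of large data \cite{KS,DWZ}, and singularities do occur. Tao \cite{Tao} constructed them for defocusing systems in dimension three. Shao, Wei and Zhang \cite{SWZ} constructed them for \eqref{NLW} itself, when $d=4$, $p\geq29$, and when $d\geq5$, $p\geq17$ (see also \cite{SWZ2} for the scalar equation).

In this paper we ask whether global regularity for large data can be restored by a random perturbation that removes no energy, and we give a positive answer. The equation we consider is
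\begin{equation}\label{SPDE}
\left\{\begin{array}{l}
\partial_t^2u(t,x)=\Delta u(t,x)-f(u(t,x))+i\,\sigma(x)\,\partial_tu(t,x)\circ\partial_tw(t,x_1),\\[6pt]
u(0,x)=u_0(x),\qquad \partial_tu(0,x)=v_0(x),
\end{array}\right.
\end{equation}
where $u$ takes values in $\C^m$ and $f=\nabla F$. The profile $\sigma$ is real, radial, smooth and compactly supported. The noise $w$ is a real, spatially homogeneous Wiener process in the variable $x_1$, and the product is taken in the Stratonovich sense. Since the noise only rotates the velocity, the energy
\begin{equation}\label{energy}
\mathcal H(u,\partial_tu)=\int_{\R^d}\Big(\frac12|\partial_tu|^2+\frac12|\nabla u|^2+F(u)\Big)dx
\end{equation}
is constant along every path.

Our starting point is an idea of Cerrai and Xie \cite{CX}. They consider a damped wave map from the line into $\mathbb S^2$, driven by the co-normal noise $(u\times\partial_tu)\circ\partial_tw$, which also rotates the velocity. They show that under a parabolic rescaling the noise disappears, its It\^o correction survives as a friction, and the solution follows a heat flow. The velocity converges only weakly. Their equation is globally well posed to begin with. We use the same mechanism to prevent blow-up, in an equation with no friction of its own.

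Let us describe what is known about the effect of noise on singularities. For Schr\"odinger equations and the Zakharov system, blow-up is prevented with high probability by a strong linear noise that does not conserve the mass \cite{BRZ,SZZ,SZZ2}. There the solution is multiplied by a geometric Brownian motion, which tends to zero. Superlinear non-conservative noises are treated in \cite{BFMZ} and a random dispersion in \cite{DT}, while a conservative potential noise can provoke blow-up \cite{dBD}. For parabolic equations, Flandoli, Galeati and Luo \cite{Gal,FL,FGL} showed that a transport noise on high modes produces an effective viscosity that delays or prevents blow-up, and Agresti \cite{Agr} applied this to the slightly hyperviscous Navier--Stokes equations. We borrow from these papers the general plan of comparing with a limiting equation that contains the It\^o correction. Their estimates rely on a viscosity already present in the equation. For supercritical stochastic wave equations, global weak solutions are available \cite{Ond}. We know of no earlier result in which an energy-conserving noise gives global smooth solutions for large data.

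\smallskip

Our first result is a law of large numbers on the whole time axis. We normalize the spectral measure $\mu$ of $w$ so that $\mu(\R)=2$, and we measure how spread out it is by
\begin{equation}\label{rho}
\rho(\mu):=\sup_{\lambda\in\R}\mu([\lambda,\lambda+1]).
\end{equation}
As $\rho(\mu)\to0$, the limiting equation is
\begin{equation}\label{damped}
\partial_t^2\bar u+\sigma^2\partial_t\bar u=\Delta\bar u-f(\bar u),\qquad \bar u(0)=u_0,\quad\partial_t\bar u(0)=v_0.
\end{equation}
We prove that if $\bar u$ is global and disperses, then $u$ is global, stays uniformly close to $\bar u$ and scatters, outside an event of probability $O(\rho(\mu)^n)$ for every $n$.

The difficulty is that the energy dissipated in \eqref{damped} is still present in \eqref{SPDE}, at high frequency. Hence no Sobolev norm above the energy can be bounded uniformly in $\mu$, although such norms are the ones needed for a supercritical problem. Two observations overcome this. First, $w$ commutes with the derivatives in $x_2,\dots,x_d$, and in the single remaining direction the energy is subcritical. Second, the noise preserves the \emph{local} conservation of energy. When $\sigma$ is radial, this turns the friction term of the Morawetz identity into a time derivative, and gives local energy decay for a noise of any strength and any correlation length.

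Our second and main result concerns the choice of $\sigma$. If $\sigma^2$ equals a large constant $\kappa$ on a large ball, then $\bar u(\kappa t)$ is close to the solution of
\begin{equation}\label{heat}
\partial_th=\Delta h-f(h),\qquad h(0)=u_0.
\end{equation}
In the defocusing case, $|h|^2$ is a subsolution of the heat equation, whatever the growth of $f$. We deduce that for every bounded set of data there is one profile $\sigma$ for which the solutions of \eqref{SPDE} are global and scatter with overwhelming probability. That a large friction transfers regularity from the heat equation to a supercritical wave equation was shown by Zelik \cite{Zel} in bounded domains. We need a version on $\R^d$, with a decay rate and with a friction of compact support, and we prove it below.

Three further facts come out of the proof. A finite number of Brownian motions is enough. The sign of $f$ matters only through the heat flow, so that the result also applies to focusing equations with an arbitrary initial velocity. Finally, if the noise may be readjusted a finite random number of times, global regularity holds almost surely.

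\section{Notations, assumptions and preliminary results}

We fix $d\geq3$ and write $x=(x_1,x')\in\R\times\R^{d-1}$ and $\jap x=(1+|x|^2)^{1/2}$. We endow $\C^m$ with the real scalar product $z\cdot\tilde z$, so that $z\cdot iz=0$, and $(\cdot,\cdot)$ is the corresponding scalar product of $L^2=L^2(\R^d;\C^m)$. We set $D\phi=(\partial_t\phi,\nabla\phi)$. A \emph{free wave} is a solution of $\partial_t^2\phi=\Delta\phi$ with $D\phi(0)\in L^2$.

Multi-indices $\alpha,\beta$ always refer to $x'$. We define
\[
\phi_\alpha:=\partial_{x'}^\alpha\phi,\qquad \norm{\phi}_{X^s}^2:=\sum_{|\alpha|\leq s}\norm{\phi_\alpha}_{L^2}^2 .
\]
We write $L^q_TE$ for $L^q(0,T;E)$, and $\E_n\xi:=(\E|\xi|^n)^{1/n}$ for a random variable $\xi$ and $n\geq2$. Constants may depend on $d$, $m$ and $f$ without mention.

\begin{Hypothesis}\label{H1}
We have $f=\nabla F$, with $F\in C^\infty(\C^m;\R)$ and $F(0)=0$. There is an integer $p\geq3$, with $p>1+4/(d-2)$, such that $f(z)=O(|z|^p)$ as $z\to0$.
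\end{Hypothesis}

No growth condition is imposed at infinity. We call $f$ \emph{defocusing} if $f(z)\cdot z\geq0$ for all $z$. The main example is $f(z)=|z|^{p-1}z$, with $p$ any odd supercritical power.

\begin{Hypothesis}\label{H2}
The spectral measure $\mu$ of $w$ is a symmetric measure on $\R$ with finite moments of all orders, and $\mu(\R)=2$.
\end{Hypothesis}

Thus $w(t,x_1)=\sum_k\xi_k(x_1)B_k(t)$, where the $B_k$ are independent Brownian motions and the $\xi_k$ are smooth real functions such that
\begin{equation}\label{cov}
\sum_k\xi_k(x_1)\xi_k(y_1)=\int_\R e^{i\lambda(x_1-y_1)}\mu(d\lambda).
\end{equation}
In particular, $\sum_k\xi_k^2=2$, and $\sum_k|\xi_k^{(j)}|^2$ is a finite constant for every $j$.

We have two examples in mind. If $\mu$ has a bounded density, the parabolically rescaled noise $\sqrt\e\,w(t/\e,x_1/\sqrt\e)$ of \cite{CX} has $\rho=O(\sqrt\e)$. The finite dimensional noise
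\begin{equation}\label{modes}
w_J(t,x_1)=\sqrt{2/J}\,\sum_{j=1}^J\big(\cos(jx_1)B_{2j-1}(t)+\sin(jx_1)B_{2j}(t)\big)
\end{equation}
has $\rho\leq2/J$.

For $M\geq1$, we denote by $\mathcal B_M$ the set of smooth pairs $(u_0,v_0)$ supported in $\{|x|\leq M\}$ such that $\norm{u_0}_{H^{d+4}}+\norm{v_0}_{H^{d+4}}\leq M$.

\subsection{Local well-posedness}

With $v=\partial_tu$, the It\^o form of \eqref{SPDE} is
\begin{equation}\label{ito}
dv=\big(\Delta u-f(u)-\sigma^2v\big)\,dt+i\sigma v\,dw.
\end{equation}

\begin{Lemma}\label{local}
For $(u_0,v_0)\in\mathcal B_M$, equation \eqref{SPDE} has a unique maximal solution $(u,v)$, defined up to a stopping time $T_*>0$, with continuous paths in $H^s$ for every $s$. Almost surely, the energy \eqref{energy} is constant, $u(t)$ and $v(t)$ are supported in $\{|x|\leq M+t\}$, and
\begin{equation}\label{criterion}
T_*<\infty\quad\Longrightarrow\quad\sup_{t<T_*}\norm{u(t)}_{L^\infty}=\infty.
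\end{equation}
Except for the conservation of energy, the same holds for \eqref{damped}, also when $\sigma$ is a constant.
\end{Lemma}

\begin{proof}
Let $s\geq d$ be an integer. In $H^{s+1}\times H^s$ the nonlinearity is locally Lipschitz, and $v\mapsto(i\sigma v\xi_k)_k$ is a bounded linear map from $H^s$ to $\ell^2(H^s)$. This gives a unique maximal solution \cite[Chapter 7]{DZ}. We have the Moser estimate
\begin{equation}\label{moser}
\norm{f(\phi)}_{H^s}\leq C_K\norm{\phi}_{L^\infty}^2\norm{\phi}_{H^s},\qquad \norm\phi_{L^\infty}\leq K.
\end{equation}
By Gronwall's lemma, the $H^{s+1}\times H^s$ norm of the solution, stopped when $\norm{u}_{L^\infty}$ reaches $K$, has finite moments on bounded time intervals. This proves \eqref{criterion} and shows that $T_*$ does not depend on $s$.

It\^o's formula may now be applied at each point $x$. It gives
\[
\partial_t\,\tfrac12\big(|v|^2+|\nabla u|^2\big)=\operatorname{div}(v\cdot\nabla u)-v\cdot f(u),
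\]
exactly as in the absence of noise. The conservation of energy and the finite speed of propagation follow in the usual way. For \eqref{damped} there is only the additional term $-\sigma^2|v|^2$.
\end{proof}

\subsection{Anisotropic inequalities}

We define $r_0$, $r_1$ and $\gamma(q,r)$ by
\[
\frac12-\frac1{r_0}=\frac{p-1}{r_1}=\frac{p+1}{pd},\qquad \gamma(q,r):=d\Big(\frac12-\frac1r\Big)-\frac1q.
\]
Then $\gamma(p,r_0)=1$ and $\gamma(p,r_1)=d/2-2/(p-1)>1$, so that $2<r_0<r_1<\infty$. We shall use the norms
\[
\norm{\phi}_{Y_T}:=\norm\phi_{L^p_TL^{r_1}}+\norm\phi_{L^\infty_TL^\infty},\qquad \norm\phi_{S_T}:=\sum_{|\alpha|\leq d}\norm{\phi_\alpha}_{L^p_TL^{r_0}}.
\]

\begin{Lemma}\label{ineq}
For every $\Lambda\geq1$,
\begin{equation}\label{embed}
\norm\phi_{L^\infty}\leq C\big(\Lambda^{d/2}\norm{\nabla\phi}_{H^{-1}}+\Lambda^{-1/4}\norm{\nabla\phi}_{X^d}\big).
\end{equation}
Moreover, if $|\phi|$ and $|\tilde\phi|$ are bounded by $K$, then
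\begin{align}
\norm{f(\phi)}_{X^d}&\leq C_K\norm\phi_{L^{r_1}}^{p-1}\sum_{|\alpha|\leq d}\norm{\phi_\alpha}_{L^{r_0}},\label{tame}\\
\norm{f(\phi)-f(\tilde\phi)}_{L^2}&\leq C_K\big(\norm\phi_{L^{r_1}}+\norm{\tilde\phi}_{L^{r_1}}\big)^{p-1}\norm{\phi-\tilde\phi}_{L^{r_0}}.\label{lip}
\end{align}
\end{Lemma}

\begin{proof}
To obtain \eqref{embed}, we split $\int|\hat\phi(\eta)|\,d\eta$ at $|\eta|=\Lambda$ and apply the Cauchy--Schwarz inequality, using
\[
\int_{|\eta|\leq\Lambda}\frac{\jap\eta^2}{|\eta|^2}\,d\eta\leq C\Lambda^d,\qquad \int_{\R^d}|\eta|^{-3/2}\jap{\eta'}^{-2d}\,d\eta<\infty.
\]
Estimate \eqref{lip}, and the undifferentiated part of \eqref{tame}, follow from H\"older's inequality.

Let $|\alpha|=j\geq1$. Since $|f^{(l)}(\phi)|\leq C_K|\phi|^{(p-l)_+}$, the function $|\partial_{x'}^\alpha f(\phi)|$ is bounded by a finite sum of products $C_K\prod_{k=1}^l|\nabla_{x'}^{j_k}\phi|$, with $l\geq p$, $j_k\geq0$ and $\sum j_k=j$. Set
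\[
\tilde r=\frac{l-1}{p-1}\,r_1,\qquad \frac1{q_k}=\frac{1-j_k/j}{\tilde r}+\frac{j_k/j}{r_0},
\]
so that $\sum1/q_k=1/2$. The Gagliardo--Nirenberg inequality in $x'$, followed by H\"older's inequality in $x_1$, gives
\[
\norm{\nabla_{x'}^{j_k}\phi}_{L^{q_k}}\leq C\norm\phi_{L^{\tilde r}}^{1-j_k/j}\norm{\nabla_{x'}^j\phi}_{L^{r_0}}^{j_k/j}.
\]
We multiply these bounds and use $\norm\phi_{L^{\tilde r}}^{l-1}\leq K^{l-p}\norm\phi_{L^{r_1}}^{p-1}$.
\end{proof}

A pair $(q,r)\in(2,\infty)^2$ will be called \emph{good} if
\begin{equation}\label{good}
\frac1q<\frac{d-1}2\Big(\frac12-\frac1r\Big)\qquad\text{and}\qquad\gamma(q,r)>1.
\end{equation}
Since $(d-1)(p+1)>2d$, the pair $(p,r_0)$ satisfies the first condition. Hence $(p,r)$ is good for every finite $r>r_0$.

The classical Strichartz inequality \cite{KT} states that free waves satisfy $\norm\phi_{L^q_\infty L^r}\leq C\norm{D\phi(0)}_{L^2}$ if the first condition in \eqref{good} holds and $\gamma(q,r)=1$. Thus
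\begin{equation}\label{str0}
\norm\phi_{L^p_\infty L^{r_0}}\leq C\norm{D\phi(0)}_{L^2},\qquad\norm\phi_{S_\infty}\leq C\norm{D\phi(0)}_{X^d}.
\end{equation}
The next lemma shows that regularity in $x'$ alone gives all the supercritical estimates. It is a variant of the improved Strichartz estimates of Klainerman and Tataru \cite{KTa}.

\begin{Lemma}\label{str}
If $(q,r)$ is good, every free wave satisfies $\norm\phi_{L^q_\infty L^r}\leq C\norm{D\phi(0)}_{X^d}$.
\end{Lemma}

\begin{proof}
We decompose the frequency space smoothly into dyadic pieces of two kinds:
\begin{enumerate}
\item[(a)] $|\eta|\sim N$, where either $N\lesssim1$ or $|\eta'|\sim N$. In this case we set $L=N$.
\item[(b)] $|\eta_1|\sim N$ and $\jap{\eta'}\sim L$, where $1\leq L\leq N$.
\end{enumerate}
The kernel of $e^{\pm it|\nabla|}$, localized to such a piece, is bounded by
\[
k(t):=CNL^{d-1}\big(1+|t|L^2/N\big)^{-(d-1)/2}.
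\]
In case (a) this is the usual dispersive estimate. In case (b) we fix $\eta_1$ and put $\eta'=L\zeta$, so that
\[
|\eta|=|\eta_1|+\frac{L^2}{|\eta_1|}\,\frac{|\zeta|^2}{1+\sqrt{1+|\zeta|^2L^2/\eta_1^2}}.
\]
On bounded sets of $\zeta$, the last fraction is smooth and strictly convex, uniformly for $L/|\eta_1|$ bounded. The bound follows by stationary phase in $\zeta$ and integration in $\eta_1$.

By interpolation, the localized propagator maps $L^{r'}$ to $L^r$ with norm at most $Ck(t)^{1-2/r}$. This function belongs to $L^{q/2}(\R)$ by \eqref{good}. The $TT^*$ argument and Young's inequality give, for the corresponding piece $\phi^{N,L}$ of $\phi$,
\[
\norm{\phi^{N,L}}_{L^q_\infty L^r}\leq C(NL^{d-1})^{\frac12-\frac1r}(N/L^2)^{\frac1q}N^{-1}\jap L^{-d}\norm{D\phi(0)}_{X^d}.
\]
In case (a) the coefficient is $CN^{\gamma(q,r)-1}\jap N^{-d}$, and in case (b) it is at most $CN^{\frac1q-\frac12}L^{-\frac{d+1}2}$. Both are summable.
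\end{proof}

\section{Main results}

In all the statements we assume Hypotheses \ref{H1} and \ref{H2}. We denote by $\mathcal G$ the event that $T_*=\infty$, that $u$ is bounded on $[0,\infty)\times\R^d$, and that there is a free wave $u_+$ with
\[
\lim_{t\to\infty}\norm{D(u-u_+)(t)}_{L^2}=0,\qquad \tfrac12\norm{Du_+(0)}_{L^2}^2=\mathcal H(u_0,v_0).
\]
By Lemma \ref{local}, on $\mathcal G$ the solution is smooth in $x$ at all times.

\subsection{A law of large numbers}

\begin{Theorem}\label{LLN}
Let $\sigma\in C_c^\infty(\R^d;\R)$ be radial and let $(u_0,v_0)\in\mathcal B_M$. Assume that the solution $\bar u$ of \eqref{damped} is global, with $\norm{\bar u}_{Y_\infty}\leq K$. Then there is $\nu=\nu(d,p)>0$ such that, for every $n$,
\[
\P\Big(\mathcal G\cap\big\{\norm{u-\bar u}_{Y_\infty}\leq\rho(\mu)^\nu\big\}\Big)\geq1-C\rho(\mu)^n.
\]
The constant $C$ depends on $n$, $\sigma$, $M$ and $K$, but not on $\mu$.
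\end{Theorem}

\subsection{Global regularity for large data}

\begin{Theorem}\label{main}
Assume that $f$ is defocusing. For every $M\geq1$ there is a radial $\sigma\in C_c^\infty(\R^d;\R)$ such that, for every $n$,
\begin{equation}\label{mainbound}
\P(\mathcal G)\geq1-C_{n,M}\,\rho(\mu)^n
\end{equation}
for all $(u_0,v_0)\in\mathcal B_M$ and all $\mu$.
\end{Theorem}

This is a special case of the following statement.

\begin{Theorem}\label{general}
Let $f$ have arbitrary sign. For every $M\geq1$ there is a radial $\sigma\in C_c^\infty(\R^d;\R)$ such that \eqref{mainbound} holds for all $n$, all $\mu$, and all $(u_0,v_0)\in\mathcal B_M$ for which the solution of \eqref{heat} is global and satisfies
\begin{equation}\label{Hheat}
\sup_{t\geq0}\norm{h(t)}_{L^\infty}+\int_0^\infty\norm{h(t)}_{L^\infty}^2\,dt\leq M.
\end{equation}
\end{Theorem}

\subsection{An almost sure result}

\begin{Corollary}\label{as}
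Assume that $f$ is defocusing and that $(u_0,v_0)$ is smooth and compactly supported. There are stopping times $0=t_0\leq t_1\leq\cdots$, with $\P(t_j<\infty)\leq2^{-j}$, together with radial profiles $\sigma_j$ and integers $J_j$ determined by the state at time $t_j$, with the following property. If \eqref{SPDE} is driven on $[t_j,t_{j+1})$ by $\sigma_jw_{J_j}$, with $w_J$ as in \eqref{modes}, then $\P(\mathcal G)=1$.
\end{Corollary}

\begin{Remark}{\em
\begin{enumerate}
\item[1.] Theorem \ref{main} applies to the equations for which blow-up is proved in \cite{SWZ}. Theorem \ref{general} applies to $f(z)=-|z|^{p-1}z$ with $u_0=0$ and any $v_0$. If $v_0$ equals a large constant on the unit ball, the deterministic solution blows up, because near the origin it solves $\ddot u=|u|^{p-1}u$.
\item[2.] The convergence in Theorem \ref{LLN} cannot hold in the energy norm, unless $\sigma\partial_t\bar u=0$, since $\bar u$ loses energy and $u$ does not. This is the counterpart of the lack of strong convergence of the velocity in \cite{CX}.
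\item[3.] The size and the support of $\sigma$ grow with $M$, and we make no claim about small noise or about the deterministic equation. The proof uses that $w$ depends on one variable only, and it does not cover derivative nonlinearities such as wave maps. Real data give rise to complex solutions.
\end{enumerate}}
\end{Remark}

\section{Uniform estimates}

In this section $\sigma$ is radial, smooth and supported in the ball $B=\{|x|\leq R\}$, with $R\geq1$. No constant depends on $\mu$. We study the linear equation
\begin{equation}\label{L}
\partial_t\phi=\psi,\qquad d\psi=\big(\Delta\phi-\sigma^2\psi+g+\ell\big)\,dt+(i\vartheta\sigma\psi+b)\,dw,
\end{equation}
up to a stopping time $\tau\leq\infty$. Here $\vartheta\in\{0,1\}$, and $\ell$ and $b$ are supported in $B$. All processes are progressively measurable and locally bounded in time in every $H^s$. When $\vartheta=0$ and $b=0$ there is no noise, and the estimates below hold for each path, without expectations. We set
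\begin{align*}
\norm\phi_{E^s_T}&:=\norm{D\phi}_{L^\infty_TX^s}+\sum_{|\alpha|\leq s}\norm{D\phi_\alpha}_{L^2_TL^2(B)},\\
G_s&:=\norm{D\phi(0)}_{X^s}+\norm g_{L^1_\tau X^s}+\norm\ell_{L^2_\tau X^s}+\norm b_{L^2_\tau X^s}.
\end{align*}
Whenever a term is absorbed into a left-hand side, it is understood that we first stop the process so as to make it finite, and then use monotone convergence.

\subsection{Energy and local energy estimates}

\begin{Lemma}\label{ILED}
There is an integer $A=A(d)\geq d$ such that, for $0\leq s\leq d$ and $n\geq2$,
\[
\E_n\norm\phi_{E^s_\tau}\leq CR^A\,\E_nG_s,
\]
where $C$ depends only on $n$ and on an upper bound for $\norm\sigma_{C^d}$.
\end{Lemma}

\begin{proof}
In this proof, $\lesssim$ allows a constant of the type $C$, times a power of $R$ depending only on $d$. We set
\[
P=\E_n\norm{D\phi}_{L^\infty_\tau L^2},\qquad I=\E_n\big(\norm{D\phi}_{L^2_\tau L^2(B)}+\norm{\phi}_{L^2_\tau L^2(B)}\big),\qquad G=\E_nG_0.
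\]

{\em Step 1 - The energy.} Let $e=\frac12|D\phi|^2$ and let $\mathbf j=\psi\cdot\nabla\phi\in\R^d$. Since $\sum\xi_k^2=2$ and $\psi\cdot i\psi=0$, It\^o's formula gives
\begin{equation}\label{locen}
de=\big(\operatorname{div}\mathbf j+\psi\cdot(g+\ell)+\pi\big)\,dt+\psi\cdot b\,dw,
\end{equation}
where
\[
\pi:=|i\vartheta\sigma\psi+b|^2-\sigma^2|\psi|^2\leq2|\sigma\psi||b|+|b|^2.
\]
We integrate in $x$ and apply the Burkholder--Davis--Gundy inequality, together with
\begin{equation}\label{QV}
\sum_k(a\xi_k,\tilde a)^2\leq2\norm a_{L^2}^2\norm{\tilde a}_{L^2}^2.
\end{equation}
This yields
\begin{equation}\label{P}
P^2\lesssim G(G+P+I).
\end{equation}

{\em Step 2 - The Morawetz functional.} We use a standard smooth version of the multiplier of \cite{Mor},
\[
\mathcal A\phi:=\frac x{\jap x}\cdot\nabla\phi+c\,\phi,\qquad c:=\frac12\Delta\jap x-\delta\jap x^{-5},
\]
with $\delta>0$ small. By Hardy's inequality, $\norm{\mathcal A\phi}_{L^2}\leq C\norm{\nabla\phi}_{L^2}$. Integration by parts gives
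\[
(\psi,\mathcal A\psi)+(\Delta\phi,\mathcal A\phi)=\int\Big(-\nabla^2\jap x(\nabla\phi,\nabla\phi)+\delta\,\frac{|\nabla\phi|^2-|\psi|^2}{\jap x^5}+\frac12\Delta c\,|\phi|^2\Big)dx.
\]
We have $\nabla^2\jap x\geq\jap x^{-3}\,\mathrm{Id}$, $|\Delta\jap x^{-5}|\leq C\jap x^{-7}$, and
\[
-\Delta^2\jap x=\frac{(d-1)(d-3)}{\jap x^3}+\frac{6(d-3)}{\jap x^5}+\frac{15}{\jap x^7}.
\]
Hence we can fix $\delta=\delta(d)$ so that
\begin{equation}\label{bulk}
(\psi,\mathcal A\psi)+(\Delta\phi,\mathcal A\phi)\leq-\delta\int\jap x^{-7}\big(|D\phi|^2+|\phi|^2\big)\,dx.
\end{equation}

The friction contributes to the differential of $(\psi,\mathcal A\phi)$ the term
\[
-(\sigma^2\psi,\mathcal A\phi)=-\int\sigma^2\frac x{\jap x}\cdot\mathbf j\,dx-\frac12\frac d{dt}\int\sigma^2c\,|\phi|^2\,dx,
\]
which is neither small nor signed. However, since $\sigma$ is radial, $\sigma^2x/\jap x=-\nabla\omega$, where
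\[
\omega(x):=\int_{|x|}^\infty\sigma(r)^2\frac r{\jap r}\,dr,\qquad 0\leq\omega\lesssim\mathbf 1_B.
\]
By \eqref{locen}, the first integral is cancelled by the differential of $\int\omega e\,dx$. We are thus led to
\[
\mathcal M:=(\psi,\mathcal A\phi)+\int\omega e\,dx+\frac12\int\sigma^2c\,|\phi|^2\,dx,
\]
which satisfies $|\mathcal M|\lesssim\norm{D\phi}_{L^2}^2$ and
\begin{align*}
d\mathcal M={}&\Big((\psi,\mathcal A\psi)+(\Delta\phi,\mathcal A\phi)+(g+\ell,\mathcal A\phi+\omega\psi)+\int\omega\pi\,dx\Big)\,dt\\
&+\sum_k\big((i\vartheta\sigma\psi+b)\xi_k,\mathcal A\phi+\omega\psi\big)\,dB_k.
\end{align*}
By \eqref{QV}, the supremum of the martingale part has $L^{n/2}(\Omega)$ norm $\lesssim P(I+G)$. Together with \eqref{bulk}, this gives
\[
I^2\lesssim P^2+G(G+P+I)+PI.
\]
Therefore $I\lesssim P+G$. Inserting this in \eqref{P}, we get $P+I\lesssim G$, which is the case $s=0$.

\smallskip

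{\em Step 3 - Transversal derivatives.} Since $w$ does not depend on $x'$, the function $\phi_\alpha$ solves \eqref{L} with $g$, $\ell$ and $b$ replaced by
\[
g_\alpha,\qquad\ell_\alpha-[\partial_{x'}^\alpha,\sigma^2]\psi,\qquad b_\alpha+i\vartheta[\partial_{x'}^\alpha,\sigma]\psi.
\]
The commutators are supported in $B$ and involve only the $\psi_\beta$ with $|\beta|<|\alpha|$. Their $L^2_\tau L^2$ norms are controlled by $\norm\phi_{E^{|\alpha|-1}_\tau}$, and we conclude by induction on $s$.
\end{proof}

\subsection{Space-time estimates}

We apply Lemma \ref{ILED}, with $\sigma=0$ and $R=1$, to free waves. By scaling and duality, every $H$ supported in $\R\times B$ satisfies
\begin{equation}\label{dual}
\Big\lVert\int_\R e^{\pm it|\nabla|}H(t)\,dt\Big\rVert_{X^s}\leq CR^{1/2}\norm H_{L^2(\R;X^s)}.
\end{equation}
The passage from local energy decay to Strichartz estimates follows \cite{SmS,Bur}, and the treatment of the stochastic convolution follows \cite{BM}. We use two known results, for $q,r\in(2,\infty)$.
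\begin{enumerate}
\item[i.] (Christ--Kiselev \cite{CK}.) If $H\mapsto\int K(t,t')H(t')\,dt'$ is bounded from $L^2(\R;E_1)$ to $L^q(\R;E_2)$, for Banach spaces $E_1,E_2$, then so is its restriction to $t'<t$, with a norm larger by at most a factor $C_q$.
\item[ii.] (Burkholder's inequality \cite{NVW}.) For progressively measurable processes $\Phi_k$ with values in $E=L^q_\infty L^r$,
\[
\E_n\Big\lVert\sum_k\int_0^\infty\Phi_k\,dB_k\Big\rVert_E\leq C\,\E_n\Big(\int_0^\infty\sum_k\norm{\Phi_k}_E^2\,dt\Big)^{1/2}.
\]
\end{enumerate}

\begin{Lemma}\label{transfer}
Let $\ell=0$. Let either $\mathcal Z=L^p_\tau L^{r_0}$ and $s=0$, or $\mathcal Z=S_\tau$ and $s=d$, or $\mathcal Z=L^q_\tau L^r$ with $(q,r)$ good and $s=d$. Then
\begin{equation}\label{tr1}
\E_n\norm\phi_{\mathcal Z}\leq C\,\E_n\big(G_s+R^{1/2}\norm{\sigma^2\psi}_{L^2_\tau X^s}+\vartheta\norm{\sigma\psi}_{L^2_\tau X^s}\big),
\end{equation}
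with $C$ independent of $\sigma$ and $R$. Consequently,
\begin{equation}\label{tr2}
\E_n\big(\norm\phi_{\mathcal Z}+\norm\phi_{E^s_\tau}\big)\leq C_{n,\sigma}\,\E_nG_s.
\end{equation}
\end{Lemma}

\begin{proof}
By \eqref{str0} and Lemma \ref{str}, free waves are bounded in $\mathcal Z$ by $C\norm{D\phi(0)}_{X^s}$. We write Duhamel's formula for \eqref{L} with the free propagator $K(t)=|\nabla|^{-1}\sin(t|\nabla|)$, after multiplying all the forcing terms by $\mathbf 1_{[0,\tau)}$.

The contribution of $g$ is estimated by Minkowski's inequality, and that of $\sigma^2\psi$ by \eqref{dual} and i. For the stochastic term we set $H=(i\vartheta\sigma\psi+b)\mathbf 1_{[0,\tau)}$ and apply ii.\ to
\[
\Phi_k(t'):\ t\mapsto\mathbf 1_{t>t'}K(t-t')\big(H(t')\xi_k\big),
\]
and to its $x'$-derivatives when $\mathcal Z=S_\tau$. As the $\xi_k$ do not depend on $x'$, we have $\sum_k\norm{H\xi_k}_{X^s}^2=2\norm H_{X^s}^2$, and \eqref{tr1} follows. Combining it with Lemma \ref{ILED}, we get \eqref{tr2}.
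\end{proof}

\subsection{Estimates for the nonlinear equation}

We now work under the assumptions of Theorem \ref{LLN}, and we let constants depend on $n$, $\sigma$, $M$ and $K$. We define
\begin{equation}\label{tau}
\tau:=\inf\big\{t<T_*:\ \norm u_{Y_t}\geq K+1\big\},\qquad\inf\emptyset:=\infty.
\end{equation}
The map $t\mapsto\norm u_{Y_t}$ is continuous and starts from $\norm{u_0}_{L^\infty}\leq K$. By \eqref{criterion}, almost surely either $\tau<T_*$ or $\tau=T_*=\infty$. In both cases $\norm u_{Y_\tau}\leq K+1$.

\begin{Lemma}\label{nonlin}
For every $n\geq2$,
\[
\E_n\big(\norm u_{E^d_\tau}+\norm u_{L^p_\tau L^{2r_1}}+\norm{f(u)}_{L^1_\tau X^d}\big)\leq C.
\]
The same norms of $\bar u$, on $[0,\infty)$, are bounded by $C$.
\end{Lemma}

\begin{proof}
The function $u$ solves \eqref{L} with $\vartheta=1$, $g=-f(u)$ and $\ell=b=0$. For $\delta>0$, let
\[
\tau_j:=\tau\wedge\inf\big\{t:\ \norm u_{L^p_tL^{r_1}}^p\geq j\delta^p\big\},
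\]
so that $\tau_j=\tau$ as soon as $j>(K+1)^p\delta^{-p}$. By \eqref{tame} and H\"older's inequality in time,
\[
\norm{f(u)}_{L^1_{\tau_{j+1}}X^d}\leq C\norm u_{S_{\tau_j}}+C\delta^{p-1}\norm u_{S_{\tau_{j+1}}}.
\]
Thus, by \eqref{tr2}, the numbers $a_j=\E_n\norm u_{S_{\tau_j}}$ satisfy $a_0=0$ and
\[
a_{j+1}\leq C(1+a_j)+C\delta^{p-1}a_{j+1}.
\]
Taking $\delta$ small and iterating, we bound $\E_n\norm u_{S_\tau}$, and therefore $\E_n\norm{f(u)}_{L^1_\tau X^d}$. One more application of \eqref{tr2} gives the other two bounds. For $\bar u$ we argue in the same way, with $\vartheta=0$.
\end{proof}

\section{The convergence of $u$ - Proof of Theorem \ref{LLN}}\label{secLLN}

We write $\rho=\rho(\mu)$. By enlarging the constant in the statement, we may assume that $\rho<1$. On $[0,\tau)$ we decompose
\[
u=\bar u+Z+\zeta,
\]
where $Z$ solves \eqref{L} with zero initial data, $\vartheta=0$, $g=\ell=0$ and $b=i\sigma v\mathbf 1_{[0,\tau)}$. By Lemma \ref{nonlin},
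\begin{equation}\label{b}
\E_n\norm b_{L^2_\infty X^d}\leq C.
\end{equation}

{\em Step 1 - The stochastic convolution is small.} We use the energy of the damped wave equation at one derivative below the usual one, as in \cite{IM}. The process $Q=\partial_tZ+\sigma^2Z$ satisfies $dQ=\Delta Z\,dt+b\,dw$ and $Q(0)=0$. By It\^o's formula,
\[
d\big(\norm Z_{L^2}^2+\norm Q_{\dot H^{-1}}^2\big)=\Big(-2\norm{\sigma Z}_{L^2}^2+\sum_k\norm{b\xi_k}_{\dot H^{-1}}^2\Big)dt+2\sum_k(Q,b\xi_k)_{\dot H^{-1}}\,dB_k.
\]
The Burkholder--Davis--Gundy inequality and an absorption give
\[
\E_n\norm Z_{L^\infty_\infty L^2}\leq C\,\E_n\Big(\int_0^\infty\sum_k\norm{b\xi_k}_{\dot H^{-1}}^2\,dt\Big)^{1/2}.
\]
By Hardy's inequality and duality, the $\dot H^{-1}$ and $H^{-1}$ norms are equivalent for functions supported in $B$. Moreover, by \eqref{cov} and Plancherel's theorem,
\[
\sum_k\norm{b\xi_k}_{H^{-1}}^2=\int_\R\norm{e^{i\lambda x_1}b}_{H^{-1}}^2\,\mu(d\lambda)\leq\norm b_{L^2}^2\,\sup_{\eta_1}\int_\R\frac{\mu(d\lambda)}{\jap{\eta_1+\lambda}^2}\leq C\rho\,\norm b_{L^2}^2.
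\]
In view of \eqref{b}, we obtain
\begin{equation}\label{Z1}
\E_n\norm Z_{L^\infty_\infty L^2}\leq C\rho^{1/2}.
\end{equation}

Next, we fix a small $\theta=\theta(d,p)>0$ and define $(q,r)$ by
\[
\Big(\frac1q,\ \frac12-\frac1r\Big)=\frac1{1-\theta}\Big(\frac1p,\ \frac12-\frac1{r_0}\Big).
\]
The first condition in \eqref{good} is preserved, and $\gamma(q,r)=1/(1-\theta)>1$. So $(q,r)$ is good, and $\E_n\norm Z_{L^q_\infty L^r}\leq C$ by \eqref{tr2} and \eqref{b}. H\"older's inequality and \eqref{Z1} give
\begin{equation}\label{Z2}
\E_n\norm Z_{L^p_\infty L^{r_0}}\leq\E_n\big(\norm Z_{L^\infty_\infty L^2}^\theta\norm Z_{L^q_\infty L^r}^{1-\theta}\big)\leq C\rho^{\theta/2}.
\end{equation}

{\em Step 2 - The remainder is small.} On $[0,\tau)$ the function $\zeta$ has zero initial data and solves
\[
\partial_t^2\zeta+\sigma^2\partial_t\zeta=\Delta\zeta+f(\bar u)-f(u).
\]
We argue path by path. By \eqref{tr2} with $s=0$, and by \eqref{lip}, for $t\leq\tau$ we have
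\[
\norm{D\zeta}_{L^\infty_tL^2}+\norm\zeta_{L^p_tL^{r_0}}\leq C\int_0^t\big(\norm u_{L^{r_1}}+\norm{\bar u}_{L^{r_1}}\big)^{p-1}\big(\norm\zeta_{L^{r_0}}+\norm Z_{L^{r_0}}\big)\,dt'.
\]
The function $\norm u_{L^{r_1}}+\norm{\bar u}_{L^{r_1}}$ has norm at most $2K+1$ in $L^p(0,\tau)$. We split $[0,\tau)$ into a bounded number of intervals on which this norm is small, and iterate as in Lemma \ref{nonlin}. We obtain
\begin{equation}\label{zeta}
\norm{D\zeta}_{L^\infty_\tau L^2}+\norm\zeta_{L^p_\tau L^{r_0}}\leq C\norm Z_{L^p_\infty L^{r_0}}.
\end{equation}

{\em Step 3 - The stopping time is infinite.} Let $z=u-\bar u$. By \eqref{Z1}, \eqref{Z2}, \eqref{zeta} and Lemma \ref{nonlin},
\[
\E_n\big(\norm z_{L^p_\tau L^{r_0}}+\norm{\nabla z}_{L^\infty_\tau H^{-1}}\big)\leq C\rho^{\theta/2},\qquad\E_n\big(\norm z_{L^p_\tau L^{2r_1}}+\norm{\nabla z}_{L^\infty_\tau X^d}\big)\leq C.
\]
We interpolate $L^{r_1}$ between $L^{r_0}$ and $L^{2r_1}$, and we use \eqref{embed} with $\Lambda=\rho^{-\theta/(2d)}$. This gives $\E_n\norm z_{Y_\tau}\leq C\rho^{2\nu}$, for some $\nu=\nu(d,p)>0$. By Markov's inequality,
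\[
\P\big(\norm z_{Y_\tau}>\rho^\nu\big)\leq C\rho^{\nu n}.
\]
Outside this event we have $\norm u_{Y_\tau}<K+1$, which forces $\tau=T_*=\infty$. Since $n$ is arbitrary,
\begin{equation}\label{exit}
\P\big(\tau=\infty,\ \norm{u-\bar u}_{Y_\infty}\leq\rho^\nu\big)\geq1-C_n\rho^n.
\end{equation}

{\em Step 4 - Scattering.} It remains to show that $\mathcal G$ holds almost surely on $\{\tau=\infty\}$. Let $W(t)$ be the free wave group, which is unitary on $\dot H^1\times L^2$. For $t<\tau$,
\[
W(-t)(u,v)(t)=(u_0,v_0)-\int_0^tW(-t')\big(0,f(u)+\sigma^2v\big)\,dt'+\int_0^tW(-t')\big(0,b\,dw\big).
\]
On $\{\tau=\infty\}$, the first integral converges as $t\to\infty$, by Lemma \ref{nonlin} and \eqref{dual}. The second is a martingale, bounded in $L^2(\Omega)$ by \eqref{b}, so it converges almost surely. The limit defines $u_+$.

Finally, $u(t)$ is bounded in $L^{2d/(d-2)}\cap L^\infty$, and it tends to zero in $L^{r_1}$ along a sequence of times. Since $p+1>2d/(d-2)$, we have $\int F(u(t))\,dx\to0$ along this sequence. The conservation of energy then gives $\frac12\norm{Du_+(0)}_{L^2}^2=\mathcal H(u_0,v_0)$. \qed

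\section{The choice of $\sigma$ - Proofs of Theorems \ref{main} and \ref{general}}

This section is deterministic, apart from its last subsection. We consider data $(u_0,v_0)\in\mathcal B_M$ satisfying \eqref{Hheat}, and constants may depend on $M$. In Appendix \ref{app} we show that
\begin{equation}\label{hbound}
\sup_{t\geq0}\norm{h(t)}_{H^{d+4}}^2+\int_0^\infty\norm{h(t)}_{H^{d+4}}^2\,dt\leq C.
\end{equation}
By \eqref{heat} and \eqref{moser}, we also have $\norm{\partial_th}_{H^{d+2}}\leq C\norm h_{H^{d+4}}$.

\subsection{Parabolic rescaling}

\begin{Lemma}\label{const}
There is $\kappa=\kappa(M)\geq1$ such that the solution of
\[
\partial_t^2U+\kappa\,\partial_tU=\Delta U-f(U),\qquad U(0)=u_0,\quad\partial_tU(0)=v_0,
\]
is global, with $\sup_t\norm{U(t)}_{H^d}\leq C$. Moreover, for every $T\geq1$ there is $T'\in[T,2T]$ such that $\norm{DU(T')}_{H^d}\leq C/T$.
\end{Lemma}

\begin{proof}
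Let $\e=\kappa^{-2}$ and $U_\e(t)=U(\kappa t)$, so that
\[
\e\,\partial_t^2U_\e+\partial_tU_\e=\Delta U_\e-f(U_\e),\qquad\partial_tU_\e(0)=\e^{-1/2}v_0.
\]
Let $V$ be one of the Hilbert spaces $H^d$ and $\mathbb H:=H^d\cap\dot H^{-1}$. If $\e\,\partial_t^2z+\partial_tz-\Delta z=g$, then
\begin{equation}\label{SK}
\frac d{dt}\mathcal E_V(z)+\mathcal D_V(z)=(g,z+2\e\,\partial_tz)_V,
\end{equation}
where
\[
\mathcal E_V(z):=\tfrac14\norm z_V^2+\tfrac14\norm{z+2\e\,\partial_tz}_V^2+\e\norm{\nabla z}_V^2,\qquad\mathcal D_V(z):=\norm{\nabla z}_V^2+\e\norm{\partial_tz}_V^2.
\]
The norms $\norm{\nabla z}_{\mathbb H}$ and $\norm z_{H^{d+1}}$ are equivalent. Since $f'$ vanishes to second order at $0$, $H^d$ is an algebra, and $L^1\cap L^2\subset\dot H^{-1}$, we have
\begin{equation}\label{prod}
\norm{f'(\phi)\tilde\phi}_{\mathbb H}\leq C_L\norm\phi_{H^d}^2\norm{\tilde\phi}_{H^d},\qquad\norm\phi_{H^d}\leq L.
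\end{equation}

{\em Step 1 - Comparison with the heat flow.} We apply \eqref{SK} with $V=\mathbb H$ to $z=U_\e-h$, and we drop $V$ and $z$ from the notation. Here $\mathcal E(0)=\e^2\norm{\partial_tz(0)}_{\mathbb H}^2\leq C\e$, and
\[
g=f(h)-f(h+z)+\e f'(h)\partial_th-\e\Delta\partial_th.
\]
As long as $\mathcal E\leq1$, estimate \eqref{prod} shows that the first three terms contribute to \eqref{SK} at most
\[
C\big(\norm h_{H^d}^2+\mathcal D\big)\mathcal E+C\e\norm h_{H^d}^2.
\]
After an integration by parts, the last term contributes at most
\[
\e\norm{\nabla\partial_th}_{\mathbb H}\norm{\nabla z}_{\mathbb H}+2\e^2\norm{\Delta\partial_th}_{\mathbb H}\norm{\partial_tz}_{\mathbb H}\leq\tfrac14\mathcal D+C\e^2\norm h_{H^{d+4}}^2.
\]
Hence there is $\delta>0$, independent of $\e$, such that as long as $\mathcal E\leq\delta$,
\[
\frac d{dt}\mathcal E+\frac12\mathcal D\leq C\norm h_{H^{d+4}}^2(\mathcal E+\e).
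\]
By \eqref{hbound} and Gronwall's lemma, $\mathcal E(t)+\int_0^t\mathcal D\,dt'\leq C\e$. We fix $\e$ so small that $C\e<\delta$. Then the bound persists, and $U$ is global by \eqref{criterion}.

\smallskip

{\em Step 2 - Decay.} From now on $\kappa$ is fixed, and constants may depend on it. We write $\mathcal E$ and $\mathcal D$ for $\mathcal E_{H^d}(U_\e)$ and $\mathcal D_{H^d}(U_\e)$. Step 1 and \eqref{hbound} give $\sup_t\mathcal E+\int_0^\infty\mathcal E\,dt\leq C$, while \eqref{SK} and \eqref{prod} give
\[
\frac d{dt}\mathcal E+\mathcal D\leq C\mathcal E^2.
\]
Let $S=T/\kappa$. There is $S_0\leq S$ with $\mathcal E(S_0)\leq C/S$. As $\mathcal E$ is integrable, Gronwall's lemma yields $\int_{S_0}^\infty\mathcal D\,dt\leq C/S$. Therefore $\mathcal D(S')\leq C/S^2$ for some $S'\in[S,2S]$. Since $\mathcal D(t)=\norm{DU(\kappa t)}_{H^d}^2$, we can take $T'=\kappa S'$.
\end{proof}

\subsection{A friction with compact support}

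Let $\chi$ be a smooth radial function supported in the unit ball, with $0\leq\chi\leq1$ and $\chi=1$ for $|x|\leq1/2$. With $\kappa$ as in Lemma \ref{const} and $A$ as in Lemma \ref{ILED}, we set
\[
\sigma_R(x):=\sqrt\kappa\,\chi(x/R)^A,\qquad R\geq1.
\]
The high power of $\chi$ allows us to control the dependence on $R$ of the linear estimates.

\begin{Lemma}\label{cutoff}
Let $\sigma=\sigma_R$. If $\partial_t^2\phi+\sigma^2\partial_t\phi=\Delta\phi+g$ on $[0,T)$, with $T\leq\infty$, then
\[
\norm\phi_{Y_T}+\norm\phi_{S_T}\leq CR^{1/2}G,\qquad G:=\norm{D\phi(0)}_{X^d}+\norm g_{L^1_TX^d},
\]
with $C$ independent of $R$ and $T$.
\end{Lemma}

\begin{proof}
Let $\psi=\partial_t\phi$ and $\varpi=\sigma^2+R^{-2A}\mathbf 1_B$. By Young's inequality, for $|\beta|\leq d$,
\begin{equation}\label{young}
|\partial_{x'}^\beta(\sigma^2)|\leq CR^{-|\beta|}\chi(x/R)^{2A-|\beta|}\mathbf 1_B\leq C\varpi.
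\end{equation}
We claim that, for $|\alpha|\leq d$,
\begin{equation}\label{claim}
\norm{D\phi_\alpha}_{L^\infty_TL^2}^2+\int_0^T\!\!\int\varpi|\psi_\alpha|^2\,dx\,dt\leq CG^2.
\end{equation}
Since $\norm{\sigma_R}_{C^d}$ is bounded in $R$, Lemma \ref{ILED} gives $R^{-2A}\int_0^T\!\int_B|\psi_\alpha|^2\leq CG^2$. By the energy identity for $\phi_\alpha$ and \eqref{young},
\[
\norm{D\phi_\alpha}_{L^\infty_TL^2}^2+\int_0^T\!\!\int\sigma^2|\psi_\alpha|^2\leq CG^2+CG\norm{D\phi_\alpha}_{L^\infty_TL^2}+C\sum_{|\beta|<|\alpha|}\int_0^T\!\!\int\varpi|\psi_\beta||\psi_\alpha|.
\]
Adding these two bounds, we obtain \eqref{claim} by the Cauchy--Schwarz inequality and induction on $|\alpha|$.

Now \eqref{young} and \eqref{claim} imply $\norm{\sigma^2\psi}_{L^2_TX^d}\leq CG$. The lemma follows from \eqref{tr1}, and from \eqref{embed} with $\Lambda=1$.
\end{proof}

\subsection{Proof of Theorem \ref{general}}

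Let $T\geq M$ and $R=2(M+2T)$, and let $\bar u$ solve \eqref{damped} with $\sigma=\sigma_R$. For $t\leq2T$, the function $U(t)$ of Lemma \ref{const} is supported in $\{|x|\leq R/2\}$, where $\sigma^2=\kappa$. Hence $\bar u=U$ on $[0,2T]$. Since $R\leq6T$, there is $T'\in[T,2T]$ with
\[
\norm{D\bar u(T')}_{X^d}\leq C/R.
\]
Let $y(t)=\norm{\bar u(T'+\cdot)}_{Y_t}+\norm{\bar u(T'+\cdot)}_{S_t}$. This function is continuous, and $y(0+)\leq C/R$ by \eqref{embed}. As long as $y\leq1$, Lemma \ref{cutoff} and \eqref{tame} give
\[
y\leq C_1R^{1/2}\big(R^{-1}+y^p\big)\leq C_1R^{1/2}\big(R^{-1}+y^3\big),
\]
where $C_1$ depends only on $M$. We fix $T=T(M)$ so large that $(3C_1R^{-1/2})^3\leq R^{-1}$ and $y(0+)\leq C_1R^{-1/2}$. Then $y\leq3C_1R^{-1/2}$ implies $y\leq2C_1R^{-1/2}$, so the latter bound holds throughout the lifespan of $\bar u$.

By \eqref{criterion}, $\bar u$ is global. Using Lemma \ref{const} on $[0,T']$, we get $\norm{\bar u}_{Y_\infty}\leq K$, where $K$ and $\sigma$ depend only on $M$. Theorem \ref{LLN} now gives \eqref{mainbound}. \qed

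\subsection{Proofs of Theorem \ref{main} and Corollary \ref{as}}

Let $f$ be defocusing. By Lemma \ref{lemA} below, all the data in $\mathcal B_M$ satisfy \eqref{Hheat} with some $M'\geq M$ depending only on $M$. Theorem \ref{main} follows from Theorem \ref{general}, applied with $M'$.

For every integer $M$, let $\sigma^{(M)}$ and $K^{(M)}$ be the profile and the bound just obtained. By \eqref{exit}, there is $J^{(M)}$ such that, for the noise $\sigma^{(M)}w_{J^{(M)}}$, the stopping time \eqref{tau} satisfies $\P(\tau<\infty)\leq1/2$ for all data in $\mathcal B_M$.

Suppose that $t_j<\infty$ and that $(u,v)(t_j)$ is smooth and compactly supported. Let $M_j$ be the least integer such that this state belongs to $\mathcal B_{M_j}$. From time $t_j$ we use the noise $\sigma^{(M_j)}w_{J^{(M_j)}}$, and we let $t_{j+1}-t_j$ be the corresponding stopping time \eqref{tau}. If $t_{j+1}$ is finite, it precedes the blow-up time, so that the state at $t_{j+1}$ is again smooth and compactly supported.

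By the strong Markov property, $\P(t_j<\infty)\leq2^{-j}$. Almost surely there is a last finite $t_j$, and $\mathcal G$ holds by Step 4 of Section \ref{secLLN}. \qed

\appendix

\section{Bounds for the heat flow}\label{app}

\begin{Lemma}\label{lemA}
Let $(u_0,v_0)\in\mathcal B_M$. If $f$ is defocusing, the solution $h$ of \eqref{heat} is global and satisfies \eqref{Hheat}, with $M$ replaced by a constant depending only on $M$. For any $f$, condition \eqref{Hheat} implies \eqref{hbound}.
\end{Lemma}

\begin{proof}
By \eqref{moser}, the solution exists in every $H^s$ as long as it is bounded. In the defocusing case,
\[
(\partial_t-\Delta)|h|^2=-2|\nabla h|^2-2f(h)\cdot h\leq0.
\]
Thus $\norm{h(t)}_{L^\infty}^2\leq\min\big(\norm{u_0}_{L^\infty}^2,\ Ct^{-d/2}\norm{u_0}_{L^2}^2\big)$, which is integrable because $d\geq3$.

Assume now \eqref{Hheat}. By \eqref{moser},
\[
\frac d{dt}\norm h_{H^{d+4}}^2+2\norm{\nabla h}_{H^{d+4}}^2\leq C\norm h_{L^\infty}^2\norm h_{H^{d+4}}^2,
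\]
and Gronwall's lemma bounds $h$ in $L^\infty_\infty H^{d+4}$ and $\nabla h$ in $L^2_\infty H^{d+4}$. It follows that
\[
\norm{f(h)}_{\dot H^{-1}}\leq C\norm{f(h)}_{L^1\cap L^2}\leq C\norm h_{L^\infty}\norm h_{L^2},
\]
and therefore
\[
\frac d{dt}\norm h_{\dot H^{-1}}^2+\norm h_{L^2}^2\leq C\norm h_{L^\infty}^2\norm h_{\dot H^{-1}}^2.
\]
Since $\norm{u_0}_{\dot H^{-1}}\leq C$, a second application of Gronwall's lemma bounds $h$ in $L^2_\infty L^2$. This proves \eqref{hbound}.
\end{proof}

\end{document}
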